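\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\bm}{\mathbf m}
\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Speh}{Speh}\DeclareMathOperator{\Pol}{Pol}
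\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\St}{St}

\title{The cohomology of the basic stratum in each degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute every cohomology group of the basic stratum of a unitary Shimura variety at a split prime of good reduction, for arbitrary signatures. On the part belonging to an automorphic representation, degree minus weight is an explicit constant, and the multiplicities are given by lattice paths.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{K1,K2} Kret computed the alternating sum of the $\ell$-adic cohomology groups of the basic stratum $B$ of a Kottwitz variety at a split prime. His answer involves products of Speh representations and polynomials counting lattice paths. It does not determine the individual groups. Indeed $B$ is projective but usually singular, so weights do not determine degrees, and cancellation is possible. In this article we compute the individual groups, for all signatures and all unitary PEL Shimura varieties, compact or not.

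The answer is expressed through automorphic representations $\Pi$ of the inner form that uniformizes $B$. At $p$ this form is a product of groups $\GL_d(D)$, and $\Pi_p$ is a product of twisted Speh representations $\Speh(h_a,t_a)$. Put
\[
j(\Pi)=\sum_a\Big(c_ah_a-\binom{c_a+1}2\Big),\qquad c_a=\min(h_a,t_a).
\]
Theorem~\ref{global} says that the part of $H^k(B,\overline\Q_\ell)$ belonging to $\Pi$ is pure of weight $k-j(\Pi)$, that Frobenius is semisimple, and that the multiplicity of $\Pi$ is a coefficient of an explicit polynomial. It rests on a local result, Theorem~\ref{local}: the Ext groups from the homology of a basic affine Deligne--Lusztig variety for $\GL_n$ to an irreducible unitary representation live in a single degree.

For signatures prime to $n$ the answer follows from the pavings of de Jong--Oort and Viehmann \cite{dJO,Vi}. The top degree is governed by the classification of irreducible components \cite{Nie,ZZ}. Muller \cite{Mu} computed all the groups for signature $(1,n-1)$ and small $n$, at inert and ramified primes. We know of no earlier computation in all degrees for general signature. Inert primes and non-basic strata are not treated here.

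The proof has three steps. Section~2 reduces the local result to a statement about standard modules. It uses the homological formalism of \cite{BKM,Fu} and a count of ribbons in rectangles. Section~3 proves a vanishing theorem for line bundles on a stack of quiver representations. It uses Bezrukavnikov's exotic sheaves \cite{Be1}, and it was suggested by the Cauchy identity in \cite{BHMPS}. Section~4 joins the two by means of Zhu's unipotent categorical local Langlands correspondence \cite{Z3}, which is our main external input. We need its compatibility with parabolic induction at basic points, and we derive this in \S\ref{induction}. For split groups that compatibility is in \cite{BZCHN}; the general conjectural compatibility of \cite{HM} is not used.

\section{Notations}

We identify $\overline\Q_\ell$ with $\C$. Functors on sheaves, and zero loci and fibre products of stacks over $\C$, are derived.

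Let $F$ be a $p$-adic field with uniformizer $\varpi$, residue field $\mathbb F_q$ and Frobenius $\sigma$. Fix minuscule (possibly central) cocharacters $\mu_1,\dots,\mu_f\in\Z^n$ of $\GL_n$. Let $s$ be the sum of all their entries, and put
\[
\theta=s/n,\qquad d=\gcd(n,s),\qquad m=n/d .
\]
Let $I$ be the standard Iwahori subgroup of the loop group, and let $\omega\in\GL_n(F)$ be the standard element normalizing $I$ with $\omega^n=\varpi$. The element $\tau=\omega^s$ is basic. Its $\sigma$-centralizer is $J=\GL_d(D)$, where $D$ is a division algebra of degree $m$, and $I_J=I\cap J$ is an Iwahori subgroup. The group $J$ acts on the perfect scheme
\[
X=\{(x_0,\dots,x_f)\in \mathrm{Gr}^{f+1}\ :\ \mathrm{inv}(x_{l-1},x_l)=\mu_l,\ x_f=\tau\sigma(x_0)\},
\]
where $\mathrm{Gr}$ is the affine Grassmannian. Let $H_*(X)$ be the colimit of the homology of the quasi-compact closed subschemes of $X$, and put $M_i=H_{2i}(X)$.

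We write $\Speh(h,t)$ for the Speh representation of $\GL_{ht}(D)$ built from $t$ Steinberg representations of $\GL_h(D)$. Thus $\Speh(1,d)$ is trivial and $\Speh(d,1)=\St_d$. For an irreducible product $\pi$ of unramified twists of representations $\Speh(h_a,t_a)$ we define $c_a$ and $j(\pi)$ as in the introduction. The Zelevinsky dual $\pi^\sharp$ has $h_a$ and $t_a$ exchanged. Since $c_a(h_a+t_a)-c_a^2=h_at_a$, we have
\begin{equation}\label{sum}
j(\pi)+j(\pi^\sharp)+\textstyle\sum_a c_a=d .
\end{equation}

A \emph{path} is a tuple $\nu=(\nu_1,\dots,\nu_f)$, where $\nu_l$ is a permutation of $\mu_l$. Its height $P_c(\nu)$ at $c$ is the sum of the first $c$ entries of $\sum_l\nu_l$. It is a \emph{Dyck path} if $P_c(\nu)\le c\theta$ for all $c$. The lowest path $\nu^-$ has all $\nu_l$ increasing, and we put $\mathrm{area}(\nu)=\sum_c(P_c(\nu)-P_c(\nu^-))$.

Write $\mathsf h_e$ and $\mathsf s_\lambda$ for the complete symmetric functions and the Schur functions. Define a linear map $C$ from symmetric functions of degree $d$ to $\Z[u]$ by
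\[
C(\mathsf h_{d_1}\cdots\mathsf h_{d_k})=\sum_\nu u^{\mathrm{area}(\nu)},
\]
where $\nu$ runs over the Dyck paths with $P_c(\nu)=c\theta$ for $c=m(d_1+\dots+d_i)$, $1\le i\le k$. This is well defined, because permuting the $k$ pieces of a path preserves its area. Finally put
\[
\Pol(\pi)=(-1)^{j(\pi)}\,C\Big(\prod_a\mathsf s_{(t_a^{h_a})}\Big).
\]

\section{Computation of some Ext groups}

\subsection{The affine Hecke algebra}
Let $Q$ be $q$ or $q^{-1}$, and put $v=Q^m$. Fix a total order on $\C^\times$ in which the cosets of $Q^\Z$ are intervals and $z<Qz$. The Iwahori--Hecke algebra of $J$ is isomorphic to the affine Hecke algebra $H=H_d$ of $\GL_d$. We use generators $T_1,\dots,T_{d-1}$ and $z_1^{\pm1},\dots,z_d^{\pm1}$ with $(T_i-v)(T_i+1)=0$ and $T_iz_iT_i=vz_{i+1}$. The \emph{weights} of a module are the joint eigenvalues of the $z_i$.

The product $\pi_1\times\dots\times\pi_k$ is induced from $\pi_1\otimes\dots\otimes\pi_k$ and coinduced from $\pi_k\otimes\dots\otimes\pi_1$. Its weights are the shuffles of weights of the factors. The anti-automorphism fixing the generators gives a duality $*$ which fixes irreducible modules. The automorphism $T_i\mapsto -vT_{d-i}^{-1}$, $z_i\mapsto z_{d+1-i}$ gives an exact functor $\sharp$ inducing the Zelevinsky involution. Both reverse the order of products. The algebra $H$ has global dimension $d$. For $\pi$ irreducible and $M$ finitely generated there is a duality, natural in $M$ \cite{NP}:
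\begin{equation}\label{duality}
\Ext^e(M,\pi)\cong\Ext^{d-e}(\pi^\sharp,M)^\vee .
\end{equation}

A \emph{segment} is a set $S=\{z,vz,\dots,v^{e-1}z\}$. Let $Z(S)$ and $L(S)$ be the characters of $H_e$ whose weight is $S$ in increasing, respectively decreasing, order. Let $\tilde Z(S)$ be the universal unramified twist of $Z(S)$ over the local ring of $\mathbb G_m$ at $1$. If $\rho$ is irreducible with central character $S$, then two neighbours $z,vz$ occur in the same order in all weights of $\rho$. Call the pair a \emph{descent} if $vz$ comes first. The computation of extensions between generalized Steinberg representations \cite{Or} gives
\begin{equation}\label{descent}
\Ext^i(\tilde Z(S),\rho)\ne0\iff \rho\text{ has exactly $i$ descents.}
\end{equation}

Take a rectangle with $h$ rows and $t$ columns, and give the box in row $a$ and column $b$ the \emph{content} $zv^{b-a}$. We call $z$ the \emph{corner}. Every skew subshape defines an irreducible module, whose weights are the content sequences of its standard tableaux. Restriction to a parabolic subalgebra is the sum over all ways of cutting the shape into successive skew shapes \cite{Ram}. The whole rectangle gives a twist of $\Speh(h,t)$.

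Call $\pi$ \emph{balanced} if it is an irreducible product of such modules, and every coset of $v^\Z$ contains an element that occurs $c_a$ times as a content in each factor $a$ supported on that coset. By the classification of the unitary dual of $\GL_d(D)$ (see \cite{Se}), an irreducible unitary representation with $I_J$-fixed vectors is an irreducible product of twisted Speh modules whose central exponents, measured in powers of $v$, have real part in $(-\frac12,\frac12)$. On one coset the centres therefore differ by at most $\frac12$. Since the contents nearest to the centre of a rectangle occur $\min(h,t)$ times, \emph{unitary representations and their unramified twists are balanced}.

\subsection{Resolutions by standard modules}
Order segments by their largest elements, and in case of a tie let the shorter one be larger. For a multisegment $\bm=(S_1\ge\dots\ge S_k)$ put $k(\bm)=k$ and
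\[
Z(\bm)=Z(S_1)\times\dots\times Z(S_k).
\]
Define $L(\bm)$ and $\tilde Z(\bm)$ likewise, so that $L(\bm)=Z(\bm)^{*\sharp}$. By \cite{Ze}, the module $Z(\bm)^*$ has an irreducible socle, every irreducible module arises in this way exactly once, and the matrix of multiplicities is unitriangular.

\begin{lemma}\label{resolution}
In the derived category, a finite dimensional module $\pi$ is an iterated extension of objects $Z(\bm)^*[-i]$ for which $\Ext^i(\tilde Z(\bm),\pi)\neq0$.
\end{lemma}

\begin{proof}
Suppose that a weight of $Z(\bm')$ is a concatenation of permutations of $S_1,\dots,S_k$. Then $S_1$ is a union of initial pieces of segments of $\bm'$. The piece containing $\max S_1$ lies between $S_1$ and $S_1'$ in our order. Hence $S_1\le S_1'$, and equality forces that piece to be both $S_1$ and a whole segment of $\bm'$. By induction $\bm\le\bm'$ lexicographically, and if $\bm=\bm'$ the weight is that of $\bigotimes Z(S_i)$.

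The two adjunctions and \eqref{descent} now show that $\RHom(\tilde Z(\bm),Z(\bm')^*)$ vanishes for $\bm\ne\bm'$, and is nonzero and in degree $0$ for $\bm=\bm'$. They also show that $\RHom(Z(\bm)^*,Z(\bm')^*)=0$ unless $\bm'\le\bm$. With unitriangularity, this gives a filtration of $\pi$ having one piece in the triangulated category generated by each $Z(\bm)^*$. As $Z(\bm)^*$ has only scalar endomorphisms, that category has a bounded $t$-structure whose heart consists of the iterated self-extensions of $Z(\bm)^*$. The functor $\RHom(\tilde Z(\bm),-)$ is $t$-exact and conservative on it, and kills the other pieces.
\end{proof}

\begin{lemma}\label{ribbons}
Let $\pi$ be an irreducible product of twisted Speh modules. If $\Ext^i(\tilde Z(\bm),\pi)\ne0$, then $i+k(\bm)\le d-j(\pi^\sharp)$.
\end{lemma}

\begin{proof}
Since $\pi$ is irreducible, we may order its factors so that their corners satisfy $\zeta_1\le\dots\le\zeta_r$. By Mackey's formula, the restriction of $\pi$ to the parabolic subalgebra of $\bm$ is filtered by modules $\bigotimes_{l=1}^k(\rho_{l1}\times\dots\times\rho_{lr})$, where $\rho_{1a},\dots,\rho_{ka}$ are successive skew shapes filling the $a$-th rectangle. Choose one that contributes to $\Ext^i$.

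The product $\rho_{l1}\times\dots\times\rho_{lr}$ is coinduced. Comparing central characters, we see that the contents of $\rho_{lr},\dots,\rho_{l1}$ cut $S_l$ into consecutive subsegments, possibly empty, in increasing order. So each $\rho_{la}$ is a ribbon. Two horizontally adjacent boxes of a ribbon give a pair that is not a descent in any constituent of the product. The segments contain $d-k$ pairs of neighbours. By \eqref{descent}, the total number of horizontal adjacencies in the ribbons is therefore at most $d-k-i$.

Represent a partition in the $a$-th rectangle by $h_a$ beads, placed at the contents of the boxes just to the right of its rows. Initially all beads are at positions $\le\zeta_a$. At time $l$ we add the ribbon $\rho_{la}$. If its contents run from $z$ to $z'$, a bead jumps from $z$ to $vz'$, and the number of horizontal adjacencies is the number of empty positions that it passes.

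Call the jump \emph{final} if $z'=\max S_l$. As $\max S_l$ decreases weakly with $l$, a bead never moves after a final jump. A non-final jump in rectangle $a$ lands where a simultaneous jump in some rectangle $a'<a$ starts. Since $\zeta_{a'}\le\zeta_a$, induction on $l$ shows that all jumps in rectangle $a$ start, and all non-final ones land, at positions $\le\zeta_a$.

Thus positions $>\zeta_a$ are reached only by final jumps, and in decreasing order. Those occupied at the end are $\zeta_av^{t_a+1-e}$ for $1\le e\le c_a$. The jump to the $e$-th of them passes at least $t_a-e$ empty positions. Hence
\[
d-k-i\ge\sum_a\sum_{e=1}^{c_a}(t_a-e)=j(\pi^\sharp).\qedhere
\]
\end{proof}

\begin{proposition}\label{tilting}
Let $M$ be a finitely generated $H$-module such that, for every $\bm$,
\begin{equation}\label{T}
\Ext^e(Z(\bm),M)=0\ \text{ for }e\ne k(\bm),\qquad \Ext^e(L(\bm),M)=0\ \text{ for }e\ne d.
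\end{equation}
If $\pi$ is balanced, then $\Ext^e(M,\pi)=0$ for $e\ne j(\pi)$.
\end{proposition}

\begin{proof}
Apply the two lemmas to $\pi^\sharp$, and then apply $*$. We find that $\pi^\sharp$ is an extension of objects $Z(\bm)[i]$ with $i+k(\bm)\le d-j(\pi)$. So $\Ext^e(\pi^\sharp,M)=0$ for $e>d-j(\pi)$.

Next apply the lemmas to $\pi$, and then apply $\sharp$. We find that $\pi^\sharp$ is an extension of objects $L(\bm)[-i]$ with $i+k(\bm)\le d-j(\pi^\sharp)$. Here $\bm$ has the central character of $\pi$, so $k(\bm)\ge\sum c_a$ because $\pi$ is balanced. By \eqref{sum} we get $i\le j(\pi)$. So $\Ext^e(\pi^\sharp,M)=0$ for $e<d-j(\pi)$. Now use \eqref{duality}.
\end{proof}

\section{Lattice paths and line bundles}\label{quiver}

Fix intervals $[b_i,b_i']\subset\Z$, $1\le i\le k$, with $b_1\le\dots\le b_k$ and with cardinalities divisible by $m$. Put $A_c=\{i: c\in[b_i,b_i']\}$. Let $\cZ$ be the derived stack of the following data:
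\begin{itemize}
\item vector spaces $E_c$ with increasing filtrations, whose graded piece $E_{c,i}$ is a line for $i\in A_c$ and zero otherwise;
\item endomorphisms $x_c$ of $E_c$ that lower the filtration;
\item filtered maps $y_c\colon E_c\to E_{c+1}$, with $x_{c+1}y_c-y_cx_c=0$ in the space of maps that lower the filtration.
\end{itemize}
For $b_i-1\le c\le b_i'$ put $\theta_{i,c}=(c-b_i+1)\theta$. In the \emph{weak case} put $L_{i,c}=\lfloor\theta_{i,c}\rfloor$. In the \emph{strict case} replace this by $\lceil\theta_{i,c}\rceil-1$ whenever $b_i\le c<b_i'$. Define
\[
\cL=\bigotimes_{i,c}E_{c,i}^{\,L_{i,c}-L_{i,c-1}} .
\]

\begin{theorem}\label{vanishing}
Let $V$ be a representation of $\prod_c\GL(E_c)$. In both cases $R\Gamma(\cZ,\cL^{-1}\otimes V)$ is concentrated in degree $0$. Its dimension is the number of weights $(\nu_{i,c})$ of $V$, with multiplicity, such that $\sum_{c'\le c}\nu_{i,c'}\le L_{i,c}$ for all $i$ and $c$, with equality for $c=b_i'$.
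\end{theorem}

We will push forward one vertex $c$ at a time, and show that a certain class of complexes is preserved.

\subsection{One vertex}
For a finite ordered set $A$, let $\cN_A=\mathfrak n/B$ be the stack of spaces $E$ with a full flag indexed by $A$ and an endomorphism $x$ lowering it. For $a\in\Z^A$ put $\cO(a)=\bigotimes E_i^{-a_i}$, where the $E_i$ are the graded lines. Cohomology on $\cN_A$ is computed by the torus invariants of the Lie algebra cochain complex of $\mathfrak n$. Hence $\RHom(\cO(e),\cO(a))$ is finite dimensional, is $\C$ for $e=a$, and vanishes unless $e-a$ is a sum of positive roots. So the $\cO(a)$ form a full exceptional collection. A perfect complex is filtered by objects $\cO(a)\otimes U_a$, where $U_a$ is the corresponding weight space of its fibre at $x=0$. We call the $a$ with $U_a\ne0$ its \emph{weights}.

Let $\rho\in\mathbb R^A$ have no two entries congruent modulo $\Z$. Write $e\prec a$ if $\sum e_i=\sum a_i$ and the increasing rearrangement of $e+\rho$ is lexicographically larger than that of $a+\rho$. This is a total order on weights with a given sum, and each weight has finitely many predecessors. Let $\nabla^\rho_a$ be the projection of $\cO(a)$ to the right orthogonal of $\{\cO(e):e\prec a\}$. It is the unique object of this orthogonal with weights $\preceq a$ and $U_a=\C$ in degree $0$. These are versions of the costandard exotic sheaves of \cite{Be1}. Adding a constant to $\rho$ changes nothing, and
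\begin{equation}\label{twist}
\nabla^\rho_a\otimes\cO(\lambda)=\nabla_{a+\lambda}^{\rho-\lambda}.
\end{equation}

\begin{lemma}\label{vertex}
\begin{enumerate}
\item If $V$ is a minuscule representation of $\GL(E)$, then $V\otimes\nabla_a^\rho$ is filtered by the $\nabla^\rho_{a-\nu}$, with $\nu$ running over the weights of $V$.
\item Add a largest element to $A$ to get $A^+$, and extend $\rho$ to $\rho^+$ by an entry less than $1+\min(a+\rho)$. The pullback of $\nabla_a^\rho$ to $\cN_{A^+}$ is $\nabla^{\rho^+}_{(a,0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be a simple root with reflection $w$. Let $\iota$ be the inclusion of the divisor where the $\alpha$-entry of $x$ vanishes; its ideal is $\cO(\alpha)$. Let $\varphi$ be the $\mathbb P^1$-bundle on this divisor that forgets the corresponding step of the flag. The functor
\[
T\cG=\mathrm{fib}\big(\cG\oplus\iota_*\varphi^*\varphi_*\iota^*\cG\to\iota_*\iota^*\cG\big)
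\]
is the autoequivalence attached to $\alpha$ in \cite{BR}. It commutes with $V\otimes-$ and with the pullback in (2), and $T\cO=\cO$.

If $\langle a,\alpha\rangle\ge0$, then $T\cO(a)$ is filtered by $\cO(a)$ and the $\iota_*\iota^*\cO(e)$ with $e=a-\alpha,\dots,wa$. If $\langle a,\alpha\rangle<0$, it is filtered by $\cO(a+\alpha)$ and the $\iota_*\iota^*\cO(e)[-1]$ with $e=a+\alpha,\dots,wa-\alpha$. In both cases $wa$ is a weight exactly once, in degree $0$. Suppose that $0<\langle\rho,\alpha\rangle<1$. Then every other weight $e$ satisfies $|\langle e+w\rho,\alpha\rangle|<|\langle a+\rho,\alpha\rangle|$, so it precedes $wa$ in the order defined by $w\rho$. By induction on the order, $T$ matches the subcategories generated by initial segments, and so
\begin{equation}\label{transport}
T\nabla_a^\rho=\nabla_{wa}^{w\rho}.
\end{equation}

Put $\xi=a+\rho$. We claim that $\nabla_a^\rho=\cO(a)$ if $\xi_j<\xi_i+1$ for all $i<j$. If $\xi$ is decreasing, adding positive roots to $a$ cannot increase the sum of the $r$ smallest entries of $\xi$, for any $r$. So it cannot produce a predecessor of $a$, and the claim holds. In general we may take $a=0$ by \eqref{twist}. We then sort $\xi$ by adjacent transpositions, using \eqref{transport} and $T\cO=\cO$.

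For arbitrary $a$ and $\rho$, twist so that $\rho\in[0,1)^A$. Then \eqref{transport} or its inverse applies to every simple reflection, and this reduces both assertions to the case where $\xi$ is decreasing. There they follow from the claim.
\end{proof}

\subsection{One edge}
Let $A'\subset A$ and $A''=A\smallsetminus A'$. Let $\cY$ be the derived stack of $(E,x)\in\cN_A$, $(E',x')\in\cN_{A'}$ and filtered $y\colon E\to E'$ with $x'y=yx$, the equation being imposed as in $\cZ$. Let $\Psi$ be pullback from $\cN_A$ to $\cY$ followed by pushforward to $\cN_{A'}$.

\begin{lemma}\label{edge}
Suppose that the entries of $\rho$ differ by less than $1$, and that those indexed by $A''$ are the smallest. If $a\in\N^A$ and $a|_{A''}=0$, then $\Psi\nabla_a^\rho=\nabla^{\rho|A'}_{a|A'}$. Otherwise $\Psi\nabla_a^\rho=0$.
\end{lemma}

\begin{proof}
Call a perfect complex \emph{polynomial} if its weights lie in $\N^A$.

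\emph{Step 1.} The functor $\Psi$ kills the right orthogonal of the polynomial complexes. Indeed, after trivializing $E'$, it is the cohomology on $\cN_A$ of the tensor product with the Koszul algebra of $\cY$. Each homogeneous piece of that algebra is built from bundles $\cO(-e)$ with $e\in\N^A$.

\emph{Step 2.} Define $\cN^\circ=\mathfrak n^\circ/B^\circ$ by setting to zero the off-diagonal entries in the rows indexed by $A''$, both in $\mathfrak n$ and in $B$. Let $\cY^\circ$ be the base change of $\cY$ along $\phi\colon\cN^\circ\to\cN_A$. Let $T''=\mathbb G_m^{A''}$. The stack $\cN_{A'}\times BT''$ maps to $\cY^\circ$ and to $\cY$: take $E=E'\oplus\bigoplus_{i\in A''}E_i$ and $x=x'\oplus0$, and let $y$ be the projection. Denote either map by $\epsilon$. We claim that, for $e\in\N^A$, restriction identifies the pushforward of $\cO(e)$ from $\cY$ or $\cY^\circ$ to $\cN_{A'}$ with $(\epsilon^*\cO(e))^{T''}$.

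We prove this with $E$ replaced by $E_{\le j}$, by induction on $j$. Once the data on $E_{<j}$ and the line $E_j$ are given, it remains to give $x$ and $y$ on a lift of $E_j$. They satisfy one equation, and are taken modulo change of the lift. For $\cY$ these choices form the total space of $K\otimes E_j^{-1}$, where
\[
K=[\,E_{<j}\xrightarrow{(x,y)}E_{<j}\oplus E'_{\le j}\xrightarrow{(-y,x')}E'_{<j}\,]
\]
is in degrees $-1,0,1$. So $\cO(e)$ pushes forward to $\cO(e_{<j})\otimes\Sym^{e_j}K^\vee$. This is built from polynomial bundles tensored with complexes from $\cN_{A'}$, so the induction hypothesis applies to it.

After restriction along $\epsilon$, the complex $K$ becomes $E_j'\oplus U\oplus U[1]$, where $U=\bigoplus_{i\in A'',\,i<j}E_i$, and $E'_j=0$ if $j\in A''$. Terms involving $U^\vee$ have no $T''$-invariants. What remains is the invariant part of $\cO(e_{<j})\otimes\Sym^{e_j}(E_j')^\vee$, as claimed. For $\cY^\circ$ the argument is the same, with $U$ absent.

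In particular, for polynomial $\cG$, the weight spaces of $\Psi\cG$ are the weight spaces $U_e$ of $\cG$ with $e|_{A''}=0$.

\emph{Step 3.} By the hypothesis on $\rho$, both $\N^A$ and its subset $\{e: e|_{A''}\ne0\}$ are initial segments for $\prec$. On the rest of $\N^A$ the order is that of $\N^{A'}$. So Steps 1 and 2 give the vanishing assertions.

Let $a=(a',0)$ with $a'\in\N^{A'}$. Let $\psi\colon\cN^\circ\to\cN_{A'}$ take the stable subspace spanned by $A'$. Let $\cG\to\phi_*\psi^*\nabla_{a'}$ be the universal map from a polynomial complex. The extra coordinates and cochains of $\cN^\circ$ involve only positive powers of the lines $E_i$, $i\in A''$. Taking $T''$-invariants, we get for $e\in\N^A$
\[
\RHom(\cO(e),\cG)=
\begin{cases}\RHom(\cO(e|_{A'}),\nabla_{a'})&\text{if }e|_{A''}=0,\\0&\text{otherwise.}\end{cases}
\]
So $\cG$ is right orthogonal to the $\cO(e)$ with $e\prec a$. By Step 1, and Step 2 for $\cY^\circ$, we have $\Psi\cG=\nabla_{a'}$. By Step 2 for $\cY$, the weights of $\cG$ are then $\preceq a$, and $U_a=\C$. Therefore $\cG=\nabla_a$.
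\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
We may assume that $V$ is a tensor product of minuscule representations. Indeed such products span the representation ring, and every irreducible representation is a summand of one.

Choose distinct, sufficiently small $\varepsilon_i>0$ with $\varepsilon_i<\varepsilon_j$ whenever $b_i'<b_j'$. Put
\[
\rho_{i,c}=\theta_{i,c}-L_{i,c}\pm\varepsilon_i ,
\]
with the plus sign in the weak case and the minus sign in the strict case. For $i\in A_c$ these numbers differ by less than $1$. Those with $b_i'=c$ are the smallest, and the others are positive. An interval with $b_i=c+1$ has $\rho_{i,c}=\pm\varepsilon_i$.

Since the $b_i$ increase, $A_c\cap A_{c+1}$ is an initial part of $A_{c+1}$, and $y_c$ lands in the corresponding subspace. By base change, the cohomology is computed by starting with $\C$ and performing three operations for each $c$ in turn:
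\begin{enumerate}
\item apply $\Psi$ for $A_c\cap A_{c+1}\subset A_c$;
\item pull back to $\cN_{A_{c+1}}$;
\item tensor with the factors of $\cL^{-1}$ and $V$ at $c+1$.
\end{enumerate}
By Lemma~\ref{edge}, Lemma~\ref{vertex} and \eqref{twist}, the complex at vertex $c$ is always filtered by unshifted objects $\nabla_a$, for the parameter $(\rho_{i,c})_i$. A choice of weights contributes $a_i=L_{i,c}-\sum_{c'\le c}\nu_{i,c'}$. It survives the next operation exactly when all $a_i\ge0$ and $a_i=0$ for $b_i'=c$. At the end $A_c$ is empty, and each surviving weight has contributed one copy of $\C$ in degree $0$.
\end{proof}

\section{The homology of affine Deligne--Lusztig varieties}

\subsection{A paving}
The following lemma is a variant of the pavings in \cite{dJO,Vi,Nie}.

\begin{lemma}\label{paving}
The space $H_*(X)^{I_J}$ has a basis of classes of cycles defined over $\mathbb F_q$. It is indexed by the sequences $\lambda_0,\dots,\lambda_f\in\Z^n$ such that $\lambda_l-\lambda_{l-1}$ is a permutation of $\mu_l$ and $\lambda_f=\tau\lambda_0$.
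\end{lemma}

\begin{proof}
Let $X^\lambda$ be the locus where $x_l\in I\varpi^{\lambda_l}$ for all $l$. It is empty unless $\lambda$ is as stated. In that case, consider the chains $y$ with the same relative positions and orbits, and with $y_0=\varpi^{\lambda_0}$. They form an iterated fibration $Y$ in Schubert cells of Grassmannians.

Let $I^+$ be a sufficiently large finite dimensional congruence quotient of the pro-unipotent radical of $I$. Put $\tilde X=\{(g,y)\in I^+\times Y: gy\in X\}$. This is a torsor over $X^\lambda$ under the connected unipotent stabilizer of $\varpi^{\lambda_0}$. The Lang map $g\mapsto h=g^{-1}\tau\sigma(g)\tau^{-1}$ identifies $I_J^+\backslash\tilde X$ with $\{(h,y):y_f=h\varpi^{\lambda_f}\}$, which is a fibration in affine spaces over $Y$. So the invariants in the Borel--Moore homology of $X^\lambda$ are spanned by the fundamental class. These classes have even degree, so the connecting maps of the stratification vanish.
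\end{proof}

\subsection{Zhu's theorem}
Let $\mathcal H$ be the monoidal category of constructible complexes on the quotient of the loop group by $I\times I$, with Frobenius $\mathrm{Fr}$. Costandard sheaves define invertible objects $\cF_\beta$, up to isomorphism, for $\beta$ in the extended affine braid group $\mathfrak B_n$.

On the dual side let $\hat G=\GL_n(\C)$, $\tilde Y=\mathfrak n/B$ and $Y=\fg/\hat G$. The fixed stack of dilation by $Q$ on $Y$ is
\[
\Loc=\{(g,N)\in\hat G\times\fg:\ \Ad(g)N=QN\}/\hat G .
\]
It is a reduced local complete intersection. Let $\cO_{\rm ur}$ be the structure sheaf of $\{N=0\}$. Let $\Ch^{\rm sp}$ be $!$-pullback and pushforward along $\tilde Y\times_Y\tilde Y\leftarrow\tilde Y\times_Y\Loc\to\Loc$.

We use the following results of Zhu \cite[\S\S2--5]{Z3}, in which $Q=q^{\pm1}$ is fixed by a convention.
\begin{enumerate}
\item[(Z1)] There is a functor $\Ch$ from $\mathcal H$ to sheaves on the stack of isocrystals, with cyclicity isomorphisms $\Ch(\cF*\cG)\cong\Ch(\cG*\mathrm{Fr}\,\cF)$. The point $\tau$ gives a fully faithful functor $i_*$ from the derived category of smooth representations of $J$, with right adjoint $i^!$. One has $\Ch(\cF_\tau)=i_*\,\text{c-Ind}_{I_J}^J\C$.
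\item[(Z2)] There is a monoidal equivalence $\mathbb B$ from $\mathcal H$ to coherent complexes on $\tilde Y\times_Y\tilde Y$, which takes $\mathrm{Fr}$ to the dilation. It takes Wakimoto sheaves to the twists of the unit by the line bundles $\cO(\lambda)$. For a finite simple reflection $w$, it takes one of $\cF_w^{\pm1}$ to the dualizing complex of the union of the components indexed by $1$ and $w$. In equal characteristic this is Bezrukavnikov's equivalence \cite{Be2}.
\item[(Z3)] Taking categorical traces of $\mathbb B$ gives a fully faithful functor $\LL$ from the thick subcategory generated by the image of $\Ch$ to coherent complexes on $\Loc$. One has $\LL\Ch\cong\Ch^{\rm sp}\mathbb B$, compatibly with cyclicity.
\item[(Z4)] This subcategory contains the direct image $\mathcal S$ of the dualizing sheaf of the stack of local shtukas of type $(\mu_l)$. The complex $i^!\mathcal S$ computes $H_*(X)$, which is finitely generated and unipotent, that is, generated by its $I_J$-invariants. Up to a shift, $\LL\mathcal S=V\otimes\cO_{\rm ur}$, where $V=\bigotimes_l V_{\mu_l}$.
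\item[(Z5)] The object $\cP_d=\LL\Ch(\cF_\tau)$ is a maximal Cohen--Macaulay sheaf. We need this only for $d=1$.
\end{enumerate}
Another convention would replace $V$ by its dual. This is harmless, since negating and reversing the $\nu_l$ preserves Dyck paths and their areas. We write $\LL(\pi)$ for $\LL i_*\pi$.

By (Z4) and Lemma~\ref{paving}, $X$ has no odd homology. Moreover $\sigma^m$ commutes with $J$, and it acts on $M_i$ by the same scalar as on $\overline\Q_\ell(i)$. Hence the spectral sequence
\begin{equation}\label{ss}
\Ext^e(\pi,M_i)\ \Longrightarrow\ \Ext^{e-2i}(\LL(\pi),\LL\mathcal S)
\end{equation}
degenerates.

\subsection{Koszul duality}
Let $P=MU\subset\hat G$ be the upper triangular parabolic subgroup with blocks $n_1,\dots,n_k$. Let $\Eis$ be pullback and pushforward along $\Loc_M\leftarrow\Loc_P\to\Loc$. The $*$- and $!$-pullbacks agree, as the relative tangent complex $[\fu\to\fu^2\to\fu]$ has rank $0$ and trivial determinant.

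Let $g_0$ be diagonal with $i$-th block $(\zeta_iQ^{-1},\dots,\zeta_iQ^{-n_i})$, where $\zeta_1\ge\dots\ge\zeta_k$. Subscripts on Lie algebras denote eigenspaces of $\Ad g_0$. Let $T$ be the diagonal torus, and let $\mathcal V=(\{g_0\}\times\mathfrak m_Q)/T\subset\Loc_M$. Put
\[
\cZ=\{(x,y)\in\fu_1\times\fp_{1/Q}:\ [x,y]=0\text{ in }\fu_{1/Q}\}/T\exp(\fu_1).
\]
This is the stack of Section~\ref{quiver}. The spaces $E_c$ are the eigenspaces of $g_0$ in decreasing order, with different cosets of $Q^\Z$ placed far apart. The next lemma is an instance of linear Koszul duality \cite{MR}.

\begin{lemma}\label{koszul}
For a character $\cL$ of $T$,
\[
\RHom\big(\Eis(\cL\otimes\cO_{\mathcal V}),V\otimes\cO_{\rm ur}\big)=\bigoplus_{r\geq 0}R\Gamma(\cZ,\cL^{-1}\otimes V)_r\,[-n-2r],
\]
where $r$ is the degree in $y$. The $r$-th summand involves only the eigenspace of $g_0$ on $V$ with eigenvalue $\cL(g_0)Q^{-r}$.
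\end{lemma}

\begin{proof}
Over $\hat G/\hat G$, the stack $\Loc$ is the total space of the complex $[\Ad g-Q\colon\fg\to\fg]$. Put $\cN=g_0U/TU$, which is $\fu_1/T\exp(\fu_1)$ via $g=g_0\exp x$. The map $\phi\colon\cN\to\hat G/\hat G$ is proper, and $\phi^!\cO=\cO[-n]$.

Over $\cN$ only the $Q$-eigenspaces matter, and the complex becomes $[\mathrm{ad}\,x\colon\fg_Q\to\fg_Q]$. The stack $\Loc_P\times_{\Loc_M}\mathcal V$ is the total space of the subcomplex $[\fp_Q\to\fu_Q]$. So its fibre over $\{N=0\}$ is the total space of $K=[\fg_Q/\fp_Q\to\fg_Q/\fu_Q]$, placed in degrees $1,2$. By adjunction, base change and duality for $\phi$, the left hand side is
\[
\RHom\big(\phi_*(\cL\otimes\Sym K^\vee),V\big)=\prod_rR\Gamma(\cN,\cL^{-1}\otimes V\otimes\Sym^rK)[-n].
\]
The trace form identifies $K[2]$ with the dual of $[\fp_{1/Q}\to\fu_{1/Q}]$. Hence $\Sym(K[2])=\cO_\cZ$. The last assertion follows by letting the central element $g_0$ act, and it shows that the product is finite.
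\end{proof}

\subsection{The case $d=1$}
Let $\mathcal X\cong\mathbb G_m\times\mathbb A^{m-1}/T$ be the component of $\Loc$ where $g$ has eigenlines $E_c$ with eigenvalues $zQ^{-c}$, $1\le c\le m$. Compare the next lemma with the classification of cuspidal sheaves in \cite{BMK}.

\begin{lemma}\label{cuspidal}
The sheaf $\cP_1$ is the line bundle $\bigotimes_c E_c^{L_c-L_{c-1}}$ on $\mathcal X$, with $L_c=\lfloor c\theta\rfloor$.
\end{lemma}

\begin{proof}
The components of $\Loc$ are indexed by the Jordan types of $N$, and the image of a component in $\hat G/\!/\hat G$ has dimension equal to the number of blocks. As $\mathrm{End}(\cP_1)=\C[\omega^{\pm1}]$, (Z5) shows that $\cP_1$ is a vector bundle on the smooth component $\mathcal X$. It is a sum of characters of $T$, and it is indecomposable. So it has the stated form for some integers $L_c$ with $L_0=0$.

The module $H_*(X)$ is free over $\C[\omega^{\pm1}]$. By Lemma~\ref{paving}, its rank is the number of paths $\nu$ with $\sum\nu_l=\tau\lambda-\lambda$ for some $\lambda$ of sum zero, which is then unique. The linear part of $\tau$ is an $m$-cycle. Numbering the coordinates along this cycle, the condition is one congruence modulo $m$ on $\sum_{l,c}c\,\nu_{l,c}$. Rotating $\nu$ changes this sum by $s$, which is prime to $m$. So the rank is $\frac1m\dim V$.

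By \eqref{ss} and Lemma~\ref{koszul}, applied to a character, the rank is also the number of paths with $P_c(\nu)\le L_c$ for all $c$, and $L_m=s$. This holds for all $(\mu_l)$ of total $s$. By linearity, for every vector in $\Z^m$ of sum $s$, exactly $(m-1)!$ of the $m!$ orderings satisfy these inequalities.

Consider a family $\mathbf b$ of $r$ blocks $(a_i,t_i)\in\Z_{>0}\times\Z$ with sum $(m,s)$. Let $f_L(\mathbf b)$ count the orderings all of whose partial sums $(a,t)$ satisfy $t\le L_a$. For $L^0_c=\lfloor c\theta\rfloor$ the count is $(r-1)!$, because exactly one rotation of each ordering qualifies.

We show that $f_L=f_{L^0}$ by induction on $r$. Split block $i$ into $a_i$ singletons of total height $t_i$, in such a way that every subset that is not a union of blocks has a sum of very large absolute value. Cut an ordering of the singletons wherever the initial part is a union of blocks. Between the cuts, the inequalities do not depend on $L$. Thus the count for the singletons is a combination, with coefficients independent of $L$, of $f_L(\mathbf b)$ and of counts for families with fewer blocks. The coefficient of $f_L(\mathbf b)$ is positive, and this completes the induction.

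Taking $r=2$ gives $L_a+L_{m-a}=s-1$. For $r=3$, a qualifying ordering then begins with a block having $t_i\le L_{a_i}$, and ends with one having $t_i>L_{a_i}$. One always exists, so $s-2\le\sum L_{a_i}\le s-1$. Put $\delta(c)=c\theta-L_c$ for $c\in\Z/m$. We have shown that $\delta(c)+\delta(-c)=1$ for $c\ne0$, and that $\delta(a_1)+\delta(a_2)+\delta(a_3)\in\{1,2\}$ for nonzero $a_i$ of sum zero. So $\delta$ is subadditive on a finite group, hence nonnegative, hence at most $1$. Since $c\theta\notin\Z$ for $0<c<m$, we get $L=L^0$.
\end{proof}

\subsection{Parabolic induction}\label{induction}

\begin{proposition}\label{eis}
Fix $\theta$. The Iwahori--Hecke algebras of the groups $\GL_d(D)$ can be identified with the algebras $H_d$ in such a way that $z_1$ is the function $z$ for $d=1$, and
\[
\LL(\pi_1\times\dots\times\pi_k)\cong\Eis\big(\LL(\pi_1)\boxtimes\dots\boxtimes\LL(\pi_k)\big).
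\]
Unitary representations then become balanced modules, with the pairs $(h_a,t_a)$ either always preserved or always reversed.
\end{proposition}

\begin{proof}
Put $Y_P=\fp/P$, so that $\tilde Y=\tilde Y_M\times_{Y_M}Y_P$. Taking $!$-pullback and pushforward along
\[
\tilde Y_M\times_{Y_M}\tilde Y_M\leftarrow\tilde Y\times_{Y_P}\tilde Y\to\tilde Y\times_Y\tilde Y
\]
gives a monoidal functor $\iota$ commuting with dilations. Base change gives $\Ch^{\rm sp}\iota\cong\Eis\Ch^{\rm sp}_M$. The same base change for the twofold convolution diagram shows that this respects cyclicity. The functor $\iota$ preserves the two kinds of objects described in (Z2). So on the objects $\mathbb B\cF_\beta$ it induces the Bernstein embedding $\prod\mathfrak B_{n_i}\to\mathfrak B_n$.

View $\mathfrak B_n$ as the fundamental group of the space of $n$-point configurations in $\C/\Z$. The Bernstein embedding places configurations at different heights. The configurations invariant under $\frac1m\Z$ give a map $\mathfrak B_d\to\mathfrak B_n$, which commutes with these embeddings up to change of base point. The braid $\tau$ is the loop that translates by $\theta$. It is central in $\mathfrak B_d$, and it is the image of the corresponding elements of the $\mathfrak B_{n_i}$. A change of base point is a conjugation, which cyclicity absorbs. Therefore $\cP_d\cong\Eis(\boxtimes\cP_{d_i})$, where $n_i=md_i$.

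For $\beta\in\mathfrak B_d$, consider the composite
\[
S_\beta\colon\ \Ch(\cF_\tau)\cong\Ch(\cF_\beta*\cF_{\beta^{-1}\tau})\cong\Ch(\cF_{\beta^{-1}\tau}*\mathrm{Fr}\,\cF_\beta)\cong\Ch(\cF_\tau).
\]
Invertible objects have only scalar automorphisms. So $S_\beta$ is well defined and compatible with products, up to scalars. For the rotation $\omega$ it is the Hecke operator of length zero. A simple generator of $\mathfrak B_d$ maps to the product of the $m$ commuting simple reflections in a $\tau$-orbit. For such a generator the construction takes place in the reductive quotient of a parahoric subgroup, with Frobenius $\Ad(\tau)\sigma$. There $S_\beta$ is convolution with the trace function of $\cF_\beta$ \cite[\S3.2]{Z2}, so it is a multiple of the corresponding Iwahori--Matsumoto generator.

By (Z3) and the first paragraph, $\Eis$ respects the operators $S_\beta$. So it induces a homomorphism of Hecke algebras taking each Bernstein generator to a multiple of the corresponding generator. For the $T_i$ the multiple is $1$, by the quadratic relation.

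For $d=1$, Lemma~\ref{cuspidal} gives $\C[z^{\pm1}]=\C[\omega^{\pm1}]$, so $z$ is a multiple of $\omega^{\pm1}$. For the composition $(1,\dots,1)$, let $z_1,\dots,z_d$ be the images of the functions $z$. They are multiples of the Bernstein elements, or of their inverses, in the usual or the reverse order. Their sum is a multiple of $\mathrm{tr}(g)$ and hence central, so the multipliers are equal. Thus the $z_i$ belong to a presentation as in Section~2. It differs from the usual one at most by a twist, an inversion and a reversal, which gives the last assertion.

For a general composition, comparing $\mathrm{tr}(g)$ again shows that the homomorphism is the standard embedding $\bigotimes H_{d_i}\to H_d$. The derived endomorphism algebras of $\boxtimes\cP_{d_i}$ and $\cP_d$ are in degree $0$. So $\Eis$ is induction along this embedding.
\end{proof}

\begin{lemma}\label{standard}
Let $\bm=(S_1\ge\dots\ge S_k)$, and take $n_i=m|S_i|$ and $\zeta_i=\max S_i$. Let $\cL$ and $\cL'$ be the characters of the weak and the strict case. Then
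\[
\LL(L(\bm))=\Eis(\cL\otimes\cO_{\mathcal V}),\qquad \LL(Z(\bm))=\Eis(\cL'\otimes\cO_{\mathcal V})[d-k].
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{eis} we may take $k=1$, so that $g_0$ is regular. Complete $\hat G/\!/\hat G$ at $g_0$; this does not affect objects supported at that point. Then $\Loc$ becomes the quotient by $T$ of the product of a central formal disc and the spectra of
\[
R_c=\C[[x_c]][N_c]/(x_cN_c),\qquad 0<c<n.
\]
Here $N_c$ is the entry $E_{c+1}\to E_c$ of $N$, and $x_c$ vanishes where the ratio of the two eigenvalues is $Q$.

The sheaf $\cP_d=\Eis(\cP_1^{\boxtimes d})$ is the sum of its weight spaces, one for each ordering of $S_1$. Each is $\cL$ tensored with a product of $R_c$-modules. If $m\nmid c$ the factor is $R_c/x_c$. If $m\mid c$, the edge $c$ joins two neighbours in $S_1$; the factor is $R_c$ if they form a descent, and $R_c/N_c$ if not.

The complexes $R_c/x_c$ and $N_cR_c[1]$ are the cones of $x_c\colon R_c/N_c\to R_c$ and of $R_c\to R_c/N_c$. Hence both $\cL\otimes\cO_{\mathcal V}$ and $\cL'\otimes\cO_{\mathcal V}[d-1]$ lie in the thick subcategory generated by $\cP_d$. Using the periodic resolution of $R_c/N_c$, we find on $T$-invariants
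\begin{align*}
\RHom(R_c,R_c/x_c)&=\C,&\RHom(R_c/N_c,R_c/x_c)&=0,\\
\RHom(R_c,N_cR_c[1])&=0,&\RHom(R_c/N_c,N_cR_c[1])&=\C.
\end{align*}
So the two objects correspond to one-dimensional modules in degree $0$. Their weights are decreasing and increasing respectively.
\end{proof}

\subsection{The local theorem}

\begin{theorem}\label{local}
The modules $M_i=H_{2i}(X)$ satisfy \eqref{T}. Let $\pi$ be an irreducible representation of $J$ that is unitary up to an unramified twist. If $\pi^{I_J}=0$, all $\Ext_J^e(M_i,\pi)$ vanish. Otherwise $\Ext^e_J(M_i,\pi)=0$ for $e\ne j(\pi)$, and
\[
\sum_i\dim\Ext_J^{j(\pi)}(M_i,\pi)\,u^i=\Pol(\pi).
\]
\end{theorem}

\begin{proof}
The case $\pi^{I_J}=0$ follows from (Z4). The tautological automorphism $g$ of $V\otimes\cO_{\rm ur}$ acts on the $M_i$ and on the spectral sequence \eqref{ss}. Fix a central character of $H$. The number $\xi_0=\cL(g_0)$ is the same for all $\bm$ with this central character, and $\cL'(g_0)=\xi_0Q^{k-d}$.

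Combine Lemmas~\ref{standard} and \ref{koszul}, Theorem~\ref{vanishing} and the degeneration of \eqref{ss}. The eigenvalues of $g$ on $\Ext^e(L(\bm),M_i)$ and on $\Ext^e(Z(\bm),M_i)$ have the form $\xi_0Q^{-r}$. This eigenvalue occurs only if
\begin{equation}\label{degrees}
e=d+2(i+r)+\kappa,\qquad\text{respectively}\qquad e=k(\bm)+2(i+r)+\kappa.
\end{equation}
The integer $\kappa$ depends only on $n$, $d$ and the shift in (Z4).

Suppose that the eigenvalue occurs in one of these groups. The completion of $M_i$ at our central character splits according to the eigenvalues of $g$ modulo the maximal ideal. So the eigenvalue occurs in $\Hom(M_i,\rho)$ for some irreducible $\rho$, and by \eqref{duality} in $\Ext^d(\rho^\sharp,M_i)$. Embed $\rho^\sharp$ in some $L(\bm')$. As $H$ has global dimension $d$, the eigenvalue occurs in $\Ext^d(L(\bm'),M_i)$. Now \eqref{degrees} forces $2(i+r)+\kappa=0$. This proves \eqref{T}, so Proposition~\ref{tilting} applies.

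The trivial representation is a quotient of $M_0=H_0(X)$. If $d>1$, it therefore cannot correspond to a module $L(S)$, which has $j=d-1$. So the pairs $(h_a,t_a)$ are preserved in Proposition~\ref{eis}, and the vanishing assertion follows.

The Euler characteristic $\chi(M_i,-)$ is additive. By \eqref{duality} and \eqref{T}, we have $\chi(M_i,Z(\bm))=\dim\Ext^d(L(\bm),M_i)$. Apply Theorem~\ref{vanishing} to the eigenspaces of $g_0$ on $V$. It shows that this dimension counts the Dyck paths that meet the line at the points prescribed by $\bm$ and satisfy
\[
\sum_c\big(\lfloor c\theta\rfloor-P_c(\nu)\big)=r=-i-\kappa/2.
\]
Thus $i-\mathrm{area}(\nu)$ is a constant. For the trivial representation the smallest $i$ and the smallest area are both $0$, so the constant is $0$. Therefore
\[
\sum_i\chi(M_i,Z(\bm))\,u^i=C(\mathsf h_{|S_1|}\cdots\mathsf h_{|S_k|}).
\]
As in \cite{K2}, we now use the dual of Tadi\'c's formula \cite{Ta}. It writes the class of $\Speh(h,t)$ as an $h\times h$ determinant whose $(a,b)$ entry is a module $Z(S)$ with $|S|=t-a+b$. The same determinant in the $\mathsf h_{t-a+b}$ is $\mathsf s_{(t^h)}$, and the formula follows.
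\end{proof}

\section{Back to Shimura varieties}

\subsection{The setting}
We fix the following data.
\begin{enumerate}
\item $\mathrm{Sh}_K$ is a PEL moduli scheme of type A as in \cite{Ko}, with group $G$ and CM centre $\mathsf F\supset\mathsf F^+$. The varieties of \cite{K2} are a special case.
\item $p\ne\ell$ is a prime of good reduction, $K_p$ is hyperspecial and $K^p$ is neat. Every place $\wp\mid p$ of $\mathsf F^+$ splits in $\mathsf F$, so that $G(\Q_p)=\Q_p^\times\times\prod_\wp\GL_n(\mathsf F^+_\wp)$. We do not require $p$ to split in $\mathsf F^+$.
\item For each $\wp$, the signatures $s_1,\dots,s_f$ at the embeddings inducing $\wp$ give cocharacters $\mu_l=(1^{s_l},0^{n-s_l})$. These define $X_\wp$, $J_\wp$ and $\Pol$ as in Section~1, with $F=\mathsf F^+_\wp$.
\item $B$ is the basic stratum over $\overline{\mathbb F}_p$, and $\cL_\xi$ is the local system of an irreducible algebraic representation $\xi$ of $G$.
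\item $G'$ is the inner form of $G$ attached to $B$. It is compact modulo the centre at infinity, agrees with $G$ at the finite places other than $p$, and has $G'(\Q_p)=\Q_p^\times\times\prod J_\wp$.
\item $\mathcal A_\xi$ is the set of automorphic representations $\Pi$ of $G'$, counted with multiplicity, such that $\Pi_\infty\cong\xi^\vee$ and $\Pi_p$ has Iwahori-fixed vectors. We put $j(\Pi)=\sum_\wp j(\Pi_\wp)$, and write $\Pi^p$ for the finite part away from $p$.
\end{enumerate}

\subsection{The main theorem}

\begin{theorem}\label{global}
For every $k$ there is a Hecke-equivariant isomorphism
\[
H^k(B,\cL_\xi)\cong\bigoplus_{\Pi\in\mathcal A_\xi}\ \bigoplus_{2i=k-j(\Pi)}(\Pi^p)^{K^p}\otimes W_i(\Pi),
\]
where
\[
\sum_i\dim W_i(\Pi)\,u^i=|\ker^1(\Q,G)|\prod_{\wp\mid p}\Pol(\Pi_\wp).
\]
For $N$ sufficiently divisible, the geometric Frobenius of $\mathbb F_{p^N}$ acts on $W_i(\Pi)$ by a scalar $\zeta_{\Pi,N}\,p^{Ni}$. Here $\zeta_{\Pi,N}$ is the value of the central character of $\Pi_p$ at an element that depends only on $N$.
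\end{theorem}

\begin{proof}
By \cite[Thm.~6.30]{RZ}, the stratum $B$ is a disjoint union of $|\ker^1(\Q,G)|$ copies of
\[
G'(\Q)\backslash\mathcal M\times G(\mathbb A_f^p)/K^p,
\]
where $\mathcal M$ is the reduced Rapoport--Zink space. By Dieudonn\'e theory \cite[Prop.~3.11]{Z1}, the perfection of $\mathcal M$ is $\Z\times\prod X_\wp$. The lattices $x_l$ are the graded pieces of the Dieudonn\'e module, moved into one piece by powers of Frobenius. A sufficiently divisible power of the descent datum is the natural Frobenius of this product, composed with a central element of $G'(\Q_p)$.

Thus $B$ is a finite union of quotients of $\mathcal M$ by cocompact discrete subgroups acting freely. The Hochschild--Serre spectral sequence and Shapiro's lemma give a spectral sequence converging to $H^*(B,\cL_\xi)$; compare \cite{Fa,Mu}. The space of automorphic forms on $G'$ is semisimple, so this spectral sequence is a direct sum over $\Pi$. The summand of $\Pi$ consists of $|\ker^1(\Q,G)|$ copies of
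\[
E_2^{e,2i}=\Ext^e_{G'(\Q_p)}\big(H_{2i}(\mathcal M),\Pi_p\big)\otimes(\Pi^p)^{K^p}.
\]
Each $\Pi_\wp$ is unitary up to an unramified twist. The factor $\Z$ contributes one dimension, in degree $0$, if $\Q_p^\times$ acts by an unramified character, and nothing otherwise. By Theorem~\ref{local} and the K\"unneth formula, only the column $e=j(\Pi)$ is nonzero, and it has the stated dimensions. The action of Frobenius is given by Lemma~\ref{paving}.
\end{proof}

\subsection{Application: weights and Betti numbers}

\begin{corollary}
Frobenius acts semisimply on $H^k(B,\overline\Q_\ell)$. The part of weight $k-j$ is the contribution of the $\Pi$ with $j(\Pi)=j$. Its dimension does not depend on $\ell$. The part of weight $k$ comes exactly from those $\Pi$ for which every $\Pi_\wp$ is a product of unramified characters.
\end{corollary}

\begin{proof}
A power of Frobenius is diagonalizable by the theorem. For trivial $\xi$ the central character of $\Pi$ has finite order, so $\zeta_{\Pi,N}$ is a root of unity. Finally, $j(\Pi)=0$ if and only if all $h_a$ equal $1$.
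\end{proof}

\begin{remark}
If $p$ splits completely, then $f=1$ and the map $C$ is multiplicative up to a power of $u$. In this case $\Pol(\pi)$ is a product of determinants of Dyck polynomials. These are the determinants that Kret expands over non-crossing paths in \cite{K2}.
\end{remark}

\section{Examples}

We take $\mathsf F^+=\Q$ and $\xi$ trivial. The table lists the contributions to the cohomology for signature $(3,3)$. Here $J=\GL_3(D)$ with $D$ a quaternion algebra, and $B$ has dimension $3$. The five Dyck paths give
\[
C(\mathsf h_3)=1+u+2u^2+u^3,\qquad C(\mathsf h_2\mathsf h_1)=u^2+u^3,\qquad C(\mathsf h_1^3)=u^3 .
\]
We omit unramified twists, and write $\mathbf 1_e$ for the trivial representation of $\GL_e(D)$.
\[
\begin{array}{c|c|c|l}
\Pi_p&j&\Pol&(\text{degree},\text{weight})\\\hline
\mathbf 1_3&0&1+u+2u^2+u^3&(0,0),\ (2,2),\ (4,4)\text{ twice},\ (6,6)\\
\mathbf 1_2\times\mathbf 1_1&0&u^2+u^3&(4,4),\ (6,6)\\
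\mathbf 1_1\times\mathbf 1_1\times\mathbf 1_1&0&u^3&(6,6)\\
\St_2\times\mathbf 1_1&1&u^2&(5,4)\\
\St_3&2&1+u&(2,0),\ (4,2)
\end{array}
\]
In particular $H^1(B)=H^3(B)=0$ at every level. The first and last polynomials agree, up to sign, with Kret's compact traces on the trivial and Steinberg representations of $\GL_6$.

A Speh representation that is neither a character nor a twist of Steinberg first occurs for signature $(4,4)$. For $\Pi_p=\Speh(2,2)$ we have $j=1$ and
\[
\Pol=C(\mathsf h_3\mathsf h_1)-C(\mathsf h_2^2)=u^3(1+u+2u^2+u^3)-u^4(1+u)^2=u^3 .
\]
So such a representation contributes only to $H^7(B)$, in weight $6$.

\end{document}
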